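\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\dist}{\mathop{\mathrm{dist}}\nolimits}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ddc}{dd^c}
\newcommand{\DSH}{{\rm DSH}}
\newcommand{\Gc}{\mathscr{G}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\wG}{\widetilde\Gamma}

\title[Absolute continuity of the equilibrium measure]{Absolute continuity of the equilibrium measure for meromorphic maps and correspondences}
\author{Claude}
\date{Autonomous unpublished manuscript}

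\begin{document}

\begin{abstract}
Consider a meromorphic self-map with dominant topological degree on a compact K\"ahler manifold of dimension $k$. We prove that its equilibrium measure is either carried by a set of Hausdorff dimension less than $2k$, or is the volume form of an invariant meromorphic pluricanonical form. The second case occurs exactly when the map is a generically finite quotient of a self-map of a manifold of Kodaira dimension zero. This manifold cannot always be chosen to be a torus, so Latt\`es rigidity fails for meromorphic maps. For correspondences, we obtain a sharp lower bound for the sum of the Lyapunov exponents and determine the case of equality.
\end{abstract}

\maketitle

\noindent {\bf Classification AMS 2020}: 32H50, 37F80, 37F05, 32U40, 14J28.

\section{Introduction}\label{sec-intro}

Let $(X,\omega)$ be a connected compact K\"ahler manifold of dimension $k$, with $\int_X\omega^k=1$, and let $f$ be a \textit{meromorphic correspondence} on $X$. Its graph is a finite sum $\Gamma=\sum\Gamma_j$ of irreducible $k$-dimensional analytic subsets of $X\times X$, each of which is mapped onto $X$ by both projections $\pi_1,\pi_2$. The \textit{dynamical degrees} of $f$ are
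$$d_p:=\lim_{n\to\infty}\|(f^n)^*(\omega^p)\|^{1/n},\qquad 0\le p\le k.$$
In particular, $d_0$ and $d_k$ are the degrees of $\pi_1$ and $\pi_2$ on $\Gamma$. The case $d_0=1$ is that of dominant meromorphic maps.

We always assume that $d_k>d_{k-1}$. By Dinh--Sibony \cite{DS}, and Guedj \cite{Gu} for rational maps, the measures $d_k^{-n}(f^n)^*(\omega^k)$ then converge to the \textit{equilibrium measure} $\mu$. Denote its Lyapunov exponents by $\chi_1\ge\dots\ge\chi_k$. Their definition for correspondences is given in Section \ref{sec-branch}. The \textit{dimension} of $\mu$ is the infimum of the Hausdorff dimensions of the Borel sets of full measure.

\medskip

Dinh and Wu \cite{DW} proved that the super-potential of $\mu$ always has a logarithmic modulus of continuity, see also \cite{LV} for Green currents. Here we determine when $\mu$ has the much stronger property of being absolutely continuous.

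Let us say that a map $f$ is \textit{of Latt\`es type} if there are a complex torus $A$ of dimension $k$, an affine map $L:A\to A$ and a dominant meromorphic map $\sigma:A\dashrightarrow X$ with $\sigma\circ L=f\circ\sigma$. Zdunik \cite{Zd} proved that a rational function on $\P^1$ whose equilibrium measure has dimension $2$ is of Latt\`es type. The same characterization for holomorphic endomorphisms of $\P^k$ follows from the works of Berteloot--Loeb \cite{BL}, Berteloot--Dupont \cite{BD}, Dinh--Dupont \cite{DD} and Dupont \cite{Du}. Related theorems for other holomorphic maps, in particular for surface automorphisms, are in \cite{Ca,CD,FT}. All these characterizations lead to tori. For meromorphic maps, the answer turns out to be different.

\medskip

An \textit{$m$-canonical form} is a non-zero meromorphic section $\Omega$ of $K_X^{\otimes m}$, $m\ge1$. If $\Omega=\phi\,(dz)^{m}$ in local coordinates, where $dz:=dz_1\wedge\dots\wedge dz_k$, we associate to it the measure
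$$|\Omega|^{2/m}:=|\phi|^{2/m}|dz|^2,\qquad |dz|^2:=i^{k^2}dz\wedge d\overline z .$$
Here is the main result.

\begin{theorem}\label{thm-map}
Let $f$ be a dominant meromorphic self-map of a compact K\"ahler manifold $X$ of dimension $k$, with $d_k>d_{k-1}$. The following properties of its equilibrium measure $\mu$ are equivalent.
\begin{enumerate}
\item $\mu$ is not singular with respect to $\omega^k$.
\item The dimension of $\mu$ is $2k$.
\item $2(\chi_1+\dots+\chi_k)=\log d_k$.
\item There are an $m$-canonical form $\Omega$ and a constant $c$ such that $f^*\Omega=c\,\Omega$ and $\mu=|\Omega|^{2/m}$.
\item There are a compact K\"ahler manifold $Y$ of dimension $k$ and of Kodaira dimension $0$, and dominant meromorphic maps $F:Y\dashrightarrow Y$ and $\pi:Y\dashrightarrow X$, such that $\pi\circ F=f\circ\pi$.
\end{enumerate}
In {\rm(5)}, one can take for $\pi$ a cyclic covering over a Zariski open subset of $X$.
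\end{theorem}

For rational maps, the relations between (1), (2) and (3) go back to \cite{Le,DD,Du}. The new point is that these properties imply (4) and (5). When $k=1$, the curve $Y$ is elliptic and we recover Zdunik's theorem. When $X$ is projective, (5) shows that absolute continuity is an algebraic property: it is preserved by field automorphisms of $\C$.

We deduce Theorem \ref{thm-map} from a statement valid for all correspondences.

\begin{theorem}\label{thm-corr}
Let $f$ be a meromorphic correspondence on $X$ with $d_k>d_{k-1}$. Then
\begin{equation}\label{eq-ineq}
2(\chi_1+\dots+\chi_k)\ge \log (d_k/d_0).
\end{equation}
Equality holds if and only if there are an $m$-canonical form $\Omega$ and constants $c_j$ such that
\begin{equation}\label{eq-inv}
\pi_2^*\Omega=c_j\,\pi_1^*\Omega\ \text{ on }\Gamma_j\qquad\text{and}\qquad |c_j|^{2/m}=d_k/d_0\qquad\text{for every }j.
\end{equation}
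For any such form, $|\Omega|^{2/m}$ has finite mass and is proportional to $\mu$.
\end{theorem}

Correspondences satisfying \eqref{eq-inv} are logarithmic analogues of the $K$-correspondences which Voisin \cite{Vo} studied on Calabi--Yau manifolds. When $d_0>1$, absolute continuity does not imply equality in \eqref{eq-ineq}. An example is the union of the graphs of $z\mapsto2z$ and $z\mapsto 3z$ on an elliptic curve.

The manifold $Y$ in Theorem \ref{thm-map} cannot be replaced by a torus.

\begin{theorem}\label{thm-ex}
There is a rational self-map of $\P^1\times\P^1$ with $d_2=16$ and $d_1<15$ whose equilibrium measure is absolutely continuous and which is not of Latt\`es type. It lifts to a projective K3 surface which is not dominated by any $2$-dimensional torus. The equilibrium measure of the lift is a smooth volume form.
\end{theorem}

Tori reappear when the degrees of the iterates grow as for an endomorphism of $\P^k$. The next statement contains the theorem of Berteloot--Dupont.

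\begin{theorem}\label{thm-lattes}
Let $f$ be a map satisfying the equivalent properties of Theorem \ref{thm-map}. If $\|(f^n)^*(\omega)\|=O(d_k^{n/k})$, then $f$ is of Latt\`es type.
\end{theorem}

The proofs on $\P^k$ rely on the Green current and its continuous potentials, which are not available here. We work instead with the density $h$ of $\mu$. The contraction of $d_k^{-1}f_*$ on d.s.h.\ functions, which is the basis of \cite{DW}, shows that $\log h$ is d.s.h. The gap between $d_k$ and $d_{k-1}$ then forces the Ricci curvature of $\mu$ to be a finite sum of hypersurfaces. So $\mu$ comes from a multi-valued holomorphic volume form on a Zariski open set. Finally, the positivity of the exponents forces the monodromy of this form to be finite.

Section \ref{sec-branch} contains the estimates on inverse branches. Theorems \ref{thm-map} and \ref{thm-corr} are proved in Section \ref{sec-proof}, and Theorems \ref{thm-ex} and \ref{thm-lattes} in Section \ref{sec-lattes}.

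\section{Inverse branches and Lyapunov exponents}\label{sec-branch}

For maps, the results of this section are essentially in \cite{BrD,DD,Gu}. We include proofs because we need them for correspondences. We refer to \cite{De} for pluripotential theory, and normalize $d^c$ so that $\ddc\log|z|^2$ is the Dirac mass at $0\in\C$.

Let $\wG$ be the disjoint union of K\"ahler desingularizations of the $\Gamma_j$, and let $\Pi_1,\Pi_2:\wG\to X$ be the induced maps. Fix a non-empty proper analytic subset $Z\subset X$ containing the images, under both $\Pi_1$ and $\Pi_2$, of the critical sets of both maps. At a point $y\notin Z$, there are $d_k$ local \textit{inverse branches} $\gamma=\Pi_1\circ\Pi_2^{-1}$, and they are local biholomorphisms. Put
$$\Lambda\phi:=d_k^{-1}f_*(\phi)=d_k^{-1}\sum_\gamma\phi\circ\gamma .$$

A function is \textit{d.s.h.}\ if it is a difference of two quasi-p.s.h.\ functions outside a pluripolar set. We use the norm $\|\phi\|_\DSH:=\|\phi\|_{L^1}+\inf\|T^+\|$, where $\ddc\phi=T^+-T^-$ with $T^\pm$ positive and closed. The following facts are taken from \cite{DS}, see also \cite[Sections 2 and 3]{DW}. The operators $\Pi_i^*$ and $(\Pi_i)_*$ preserve d.s.h.\ functions. The measure $\mu$ has no mass on pluripolar sets and satisfies $\|\phi\|_{L^1(\mu)}\lesssim\|\phi\|_\DSH$ and $\int\Lambda\phi\,d\mu=\int\phi\,d\mu$. There is $q<1$ such that
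\begin{equation}\label{eq-mass}
\|(f^n)_*(S)\|\lesssim q^nd_k^n\|S\|
\end{equation}
for positive closed $(1,1)$-currents $S$, and
\begin{equation}\label{eq-gap}
\Big\|\Lambda^n\phi-\int\phi\,d\mu\Big\|_\DSH\lesssim q^n\|\phi\|_\DSH .
\end{equation}
By density, $\Lambda^n\phi\to\int\phi\,d\mu$ in $L^1(\mu)$ for every $\phi\in L^1(\mu)$.

\medskip

A \textit{path} is a finite or infinite sequence $\xi=(\xi_1,\xi_2,\dots)$ in $\wG$ with $\Pi_1(\xi_n)=\Pi_2(\xi_{n+1})$. We write $x_0:=\Pi_2(\xi_1)$ and $x_n:=\Pi_1(\xi_n)$, so that $(x_n)$ is a backward orbit. Let $U_n$ be the dense Zariski open set of points $x_0$ such that $x_0,\dots,x_n\notin Z$ for all paths starting at $x_0$.

Choose $x_0$ with law $\mu$, and then each $\xi_{n+1}$ uniformly in $\Pi_2^{-1}(x_n)$. This defines a probability measure $\bP$ on infinite paths, invariant under the shift $\vartheta(\xi):=(\xi_2,\xi_3,\dots)$. The convergence of $\Lambda^n$ in $L^1(\mu)$ shows that $\bP$ is mixing. Almost every path avoids $Z$. It then determines germs of biholomorphisms $g_n:(X,x_0)\to(X,x_n)$, obtained by composing inverse branches. We put $J_n:=g_n^*(\omega^k)/\omega^k$ and use the Hilbert--Schmidt norm for differentials.

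Let $\tau:=\min(1/2,\dist(\cdot,Z))$ and fix a finite atlas of $X$. By the \L ojasiewicz inequality for the Jacobians of $\Pi_1$ and $\Pi_2$, there is $N_0\geq 1$ such that every inverse branch $\gamma$ at $y\notin Z$ is defined on the ball $B(y,\tau(y)^{N_0})$, and satisfies there
\begin{equation}\label{eq-loj}
\|D\gamma\|+\|(D\gamma)^{-1}\|+\|D^2\gamma\|\le\tau(y)^{-N_0}.
\end{equation}
There is a quasi-p.s.h.\ function $v\le\log\tau$, so $\log\tau\in L^1(\mu)$. Hence Oseledec's theorem applies to the cocycle $Dg_n(x_0)$. We denote its exponents by $-\chi_1\le\dots\le-\chi_k$. For a map, the $\chi_i$ are the usual Lyapunov exponents. With $\Sigma:=\chi_1+\dots+\chi_k$, we have
\begin{equation}\label{eq-jac}
\int\log J_1\,d\bP=-2\Sigma\qquad\text{and}\qquad \frac1n\log J_n(x_0)\to-2\Sigma\quad\text{a.e.\ and in }L^1(\bP).
\end{equation}

\begin{lemma}\label{lem-exp}
We have $2\chi_k\ge\log(d_k/d_{k-1})>0$.
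\end{lemma}

\begin{proof}
The constants below do not depend on $n$. On $U_n$, let $\phi_n$ be the average of $\log\|Dg_n\|^2$ over the $d_k^n$ paths of length $n$. Then $n^{-1}\int\phi_n\,d\mu\to-2\chi_k$. As $Dg_n$ is a holomorphic section of $T^*X\otimes g_n^*TX$, we have $\ddc\log\|Dg_n\|^2\ge-C(\omega+g_n^*\omega)$. Thus
$$\ddc\phi_n\ge-C(\omega+S_n)\quad\text{on }U_n,\qquad\text{where }S_n:=d_k^{-n}(f^n)_*(\omega).$$
By \eqref{eq-mass}, there are quasi-p.s.h.\ functions $s_n\le0$, bounded in $\DSH$, such that the forms $S_n-\ddc s_n$ are smooth and uniformly bounded.

By \eqref{eq-loj}, $\phi_1$ is bounded above by a d.s.h.\ function $w$. So $\phi_n\le\sum_{i<n}\Lambda^iw$. By \eqref{eq-gap}, this sum can be written as $v_n^+-v_n^-+b_n$, where $b_n\in\R$ and the $v_n^\pm\le0$ are $C'\omega$-p.s.h.\ and bounded in $\DSH$. The function $\Phi_n:=\phi_n+v_n^-+Cs_n$ is then bounded above and $C''\omega$-p.s.h.\ on $U_n$. It extends to a $C''\omega$-p.s.h.\ function on $X$, and hence $\sup\Phi_n\le\int\Phi_n\,\omega^k+O(1)$. With Jensen's inequality, this gives
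$$\int\phi_n\,d\mu\le\int\phi_n\,\omega^k+O(1)\le\log\|S_n\|+O(1).$$
It remains to note that $\|S_n\|^{1/n}\to d_{k-1}/d_k$.
\end{proof}

Let $B$ be a ball in a chart. A \textit{branch over $B$} is a holomorphic family $y\mapsto\xi(y)$ of paths avoiding $Z$, indexed by $y\in B$, with $x_0=y$. We denote it by $g=(g_n)$, where $g_n(y):=x_n$. Two distinct branches of the same length contain no common path.

The infinite branches over $B$ form a compact space, as an inverse limit of finite sets. For a closed subset $\Gc$ of this space, let $\Gc_n$ be the set of its truncations to length $n$. There is a measure $\bp$ on this space such that $\bp(\Gc)=\lim d_k^{-n}\#\Gc_n$ for closed $\Gc$: restrict the uniform measure on the paths starting at any point of $B\cap\bigcap U_n$. We regard $B\times\Gc$ as a set of paths. On this set, $\bP=\mu\otimes\bp$.

Fix $\lambda$ with $0<3\lambda<\chi_k$. A \textit{block} is a pair $(B,\Gc)$ with $\Gc$ closed, $\mu(B)>0$ and $\bp(\Gc)>0$, for which there are $M,\lambda'>0$ such that
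\begin{equation}\label{eq-block}
\|Dg_n\|\le Me^{-\lambda n},\qquad \Big\|d\log\frac{J_{n+1}}{J_n}\Big\|\le Me^{-\lambda n},\qquad \|(Dg_n)^{-1}\|\le Me^{\lambda' n}
\end{equation}
on $B$, for all $g\in\Gc$ and $n\ge0$. The oscillation of $\log J_n$ on $B$ is then uniformly bounded. Moreover, the limit
$$\rho_g:=\lim_{n\to\infty}\frac{J_n\,\omega^k}{\int_BJ_n\,\omega^k}$$
is a probability measure on $B$ with a positive continuous density.

\begin{lemma}\label{lem-block}
There are countably many blocks $(B,\Gc)$ such that the sets $B\times\Gc$ cover $\bP$-almost every path.
\end{lemma}

\begin{proof}
Choose $N$ with $1+\int\log\|Dg_N(x_0)\|\,d\bP<-3\lambda N$. For a given path, put $\tau_j:=\min\{\tau(x_i): jN\le i\le (j+1)N\}$. By \eqref{eq-loj}, there is a constant $N_1$ with the following properties. The compositions of at most $N$ inverse branches which follow the path from $x_{jN}$ are defined on $B_j:=B(x_{jN},\tau_j^{N_1})$ and avoid $Z$. On $B_j$, each such composition $\gamma$ satisfies
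$$\|D\gamma\|,\quad \|(D\gamma)^{-1}\|,\quad \big\|d\log\|D\gamma\|\big\|,\quad \big\|d\log(\gamma^*\omega^k/\omega^k)\big\|\ \le\ \tau_j^{-N_1}.$$
In particular, the composition of length $N$ satisfies $\|D\gamma\|\le b_j:=e\|D\gamma(x_{jN})\|$ on $B_j$.

Apply Birkhoff's theorem to the ergodic map $\vartheta^N$. There is a constant $\lambda'$ such that, for almost every path, there is $M_0\geq 1$ with
$$b_0\cdots b_{j-1}\le M_0e^{-3\lambda jN},\qquad \tau_j^{-N_1}\le M_0e^{\lambda jN},\qquad(\tau_0\cdots\tau_j)^{-N_1}\le M_0e^{\lambda' jN}$$
for all $j$. By induction on $j$, the map $g_{jN}$ is defined on $B(x_0,M_0^{-2})$, multiplies lengths by at most $b_0\cdots b_{j-1}$, and takes values in $B_j$. The chain rule now gives \eqref{eq-block} on this ball, for some $M$.

Finally, let $B$ run through a countable basis of balls and $M$ through the integers. Take for $\Gc$ the closed set of all branches over $B$ satisfying \eqref{eq-block}, and discard the pairs with $\bP(B\times\Gc)=0$.
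\end{proof}

\begin{lemma}\label{lem-dim}
If $2\Sigma>\log d_k$, then the dimension of $\mu$ is less than $2k$.
\end{lemma}

\begin{proof}
Fix $0<\epsilon<2\Sigma-\log d_k$, a block $(B,\Gc)$ and a ball $B'\Subset B$ with $\mu(B')>0$. By \eqref{eq-jac} and \eqref{eq-block}, we can reduce $\Gc$ so that $J_n\lesssim e^{-\epsilon n}d_k^{-n}$ on $B$, uniformly in $g\in\Gc$.

Put $E_n:=\bigcup_{g\in\Gc_n}g_n(B')$ and $r_n:=r_0e^{-\lambda'n}$. For $r_0$ small, the last inequality in \eqref{eq-block} shows that the $r_n$-neighbourhood of $E_n$ is contained in $\bigcup g_n(B)$, whose volume is $O(e^{-\epsilon n})$. So $E_n$ can be covered by $O(e^{-\epsilon n}r_n^{-2k})$ balls of radius $r_n$. Hence $E:=\limsup E_n$ has Hausdorff dimension less than $2k$.

As $x_n$ has law $\mu$, we have $\mu(E_n)\ge\mu(B')\bp(\Gc)$, and so $\mu(E)>0$. By ergodicity, almost every path meets $E$. Thus $\mu$ is carried by countably many images of subsets of $E$ under local biholomorphisms.
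\end{proof}

\section{Proof of the main theorems}\label{sec-proof}

The first lemma is a version of Ledrappier's theorem on the equality case in Pesin's formula \cite{Le}, see also \cite{Du}. The proof below does not use measurable partitions.

\begin{lemma}\label{lem-local}
Inequality \eqref{eq-ineq} holds. If it is an equality, then for every block $(B,\Gc)$, the restriction of $\mu$ to $B$ has a positive continuous density.
\end{lemma}

\begin{proof}
Let $X_n$ be the manifold of paths of length $n$ avoiding $Z$, with $X_0:=X\setminus Z$. Give it the probability measure $\vol_n:=d_0^{-n}x_n^*(\omega^k)$. The shift $\vartheta:X_n\to X_{n-1}$ sends $\vol_n$ to $\vol_{n-1}$.

Fix a block $(B,\Gc)$ and a branch $g^0$ in the support of $\bp|_\Gc$. Assume first that $\mu|_B$ is not proportional to $\rho_{g^0}$. We show that \eqref{eq-ineq} is then strict. Choose a smooth function $\phi$ with compact support in $B$ such that
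$$|\phi|\le1\qquad\text{and}\qquad\int\phi\,d\rho_{g^0}<0<\int\phi\,d\mu .$$
Let $n_0$ be large and $t>0$ small. Replace $\Gc$ by the set of its elements which agree with $g^0$ up to length $n_0$. This is still a block, with the same constants.

For $n\ge n_0$, define $w_n$ on $X_n$ to be $1+t\phi(x_0)$ on the paths belonging to a branch of $\Gc_n$, and $1$ elsewhere. For $n<n_0$, put $w_n:=1$. These functions are smooth, since $\phi$ has compact support in $B$. Define
$$W_n:=\prod_{i=0}^{n-1}w_{n-i}\circ\vartheta^i=w_n\cdot (W_{n-1}\circ\vartheta).$$
Along a branch $g\in\Gc_n$, the function $w_{n-i}\circ\vartheta^i$ is locally equal to $1$ or to $1+t\phi\circ g_i$. By \eqref{eq-block}, the oscillations of $\log W_n$ and $\log W_{n-1}\circ\vartheta$ along this branch are $O(t)$. For $n\geq n_0$, the oscillation of $\log(J_n\omega^k/\rho_{g^0})$ is $O(e^{-\lambda n_0})$. Since $\int\phi\,d\rho_{g^0}<0$, for $n_0$ large and $t$ small we obtain
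$$\int W_n\,d\vol_n-\int W_{n-1}\,d\vol_{n-1}=\frac{t}{d_0^{n}}\sum_{g\in\Gc_n}\int_B\phi\cdot(W_{n-1}\circ\vartheta)\,J_n\,\omega^k\le0$$
for all $n\ge n_0$. Hence $\int W_n\,d\vol_n\le1$. Using the bounds on the oscillations again, we get
\begin{equation}\label{eq-W}
1\ge d_0^{-n}\sum_{g\in\Gc_n}\int_BW_nJ_n\,\omega^k\gtrsim\Big(\frac{d_k}{d_0}\Big)^n\int_{B\times\Gc}W_nJ_n\,d\bP .
\end{equation}

Now regard $w_n$ as a function of an infinite path. As $\Gc$ is closed, $w_n$ converges pointwise to $w_\infty:=1+t\phi(x_0)\mathbf 1_{B\times\Gc}$. So $\log w_n\to\log w_\infty$ in $L^1(\bP)$. By the ergodic theorem, $n^{-1}\log W_n$ converges in $L^1(\bP)$ to
$$\epsilon:=\int\log w_\infty\,d\bP=\bp(\Gc)\int\log(1+t\phi)\,d\mu ,$$
which is positive for small $t$. Apply Jensen's inequality to the last integral in \eqref{eq-W} and use \eqref{eq-jac}. This gives $2\Sigma\ge\log(d_k/d_0)+\epsilon$.

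Without any assumption on $\mu|_B$, the estimate \eqref{eq-W} holds with $W_n=1$ and gives \eqref{eq-ineq}. In case of equality, we have shown that $\mu|_B=\mu(B)\rho_{g^0}$.
\end{proof}

In the next two lemmas, we assume that \eqref{eq-ineq} is an equality. By Lemmas \ref{lem-block} and \ref{lem-local}, we can write $\mu=h\,\omega^k$ with $h\in L^1(X)$, and $h>0$ on some ball $B$.

\begin{lemma}\label{lem-dsh}
We have $d_0^{-1}\Pi_1^*(\mu)=d_k^{-1}\Pi_2^*(\mu)$. Moreover, $h>0$ almost everywhere for $\omega^k$, and $\log h$ is equal almost everywhere to a d.s.h.\ function.
\end{lemma}

\begin{proof}
Both $\nu_1:=d_0^{-1}\Pi_1^*(\mu)$ and $\nu_2:=d_k^{-1}\Pi_2^*(\mu)$ are probability measures on $\wG$, and $\nu_2$ is the law of $\xi_1$. The part of $\nu_1$ which is absolutely continuous with respect to $\nu_2$ has density
$$R=\frac{d_k}{d_0}\,J_1\,\frac{h(x_1)}{h(x_0)}.$$
So $\int R\,d\nu_2\le1$, and $\log^+R$ is integrable. By \eqref{eq-jac}, the averages
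$$\frac1n\sum_{i<n}\log R\circ\vartheta^i=\log\frac{d_k}{d_0}+\frac1n\log J_n+\frac1n\log\frac{h(x_n)}{h(x_0)}$$
tend to $0$ in probability, because the law of $h(x_n)$ does not depend on $n$. Birkhoff's theorem gives $\int\log R\,d\nu_2=0$. By the equality case of Jensen's inequality, $R=1$ almost everywhere for $\nu_2$. As the masses are equal, $\nu_1=\nu_2$.

It follows that $\Lambda\mathbf 1_{\{h>0\}}=\mathbf 1_{\{h>0\}}$ almost everywhere for $\omega^k$. Take a smooth function $0\le\phi\le\mathbf 1_B$ with $\int\phi\,d\mu>0$. Then $\mathbf 1_{\{h>0\}}\ge\Lambda^n\phi$, and $\Lambda^n\phi\to\int\phi\,d\mu$ in $L^1(X)$ by \eqref{eq-gap}. So $h>0$ almost everywhere.

Now average the identity $\log R=0$ over the fibers of $\Pi_2$. We get
$$\log h=\Lambda(\log h)+\psi,\qquad\text{where }\ \psi:=d_k^{-1}(\Pi_2)_*(\log J_1)+\log(d_k/d_0).$$
The function $\log J_1=\log(\Pi_1^*\omega^k/\Pi_2^*\omega^k)$ is d.s.h.\ on $\wG$. So $\psi$ is d.s.h., and $\int\psi\,d\mu=0$ by \eqref{eq-jac}. By \eqref{eq-gap}, the series $u:=\sum_{n\ge0}\Lambda^n\psi$ defines a d.s.h.\ function with $u=\Lambda u+\psi$.

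The function $w:=\log h-u$ satisfies $\Lambda w=w$. Its negative part is $\mu$-integrable, since $h\log h$ is bounded below. For $b\in\R$, the function $w_b:=\min(w,b)$ is therefore in $L^1(\mu)$, and $\Lambda w_b\le w_b$. Both sides have the same integral, so $\Lambda w_b=w_b$. Since $\Lambda^nw_b$ converges to a constant, $w_b$ is constant. This holds for all $b$, so $w$ is constant.
\end{proof}

We can now define the Ricci curvature of $\mu$. It is the current given in local coordinates by
$$\Delta:=-\ddc\log\big(\mu/|dz|^2\big).$$
It differs from $-\ddc\log h$ by a smooth closed form. So it is the difference of two positive closed $(1,1)$-currents on $X$.

\begin{lemma}\label{lem-div}
The current $\Delta$ is a finite real linear combination of currents of integration on hypersurfaces.
\end{lemma}

\begin{proof}
Siu's decomposition theorem gives
$$\Delta=\sum_H a_H[H]+R^+-R^- .$$
Here $H$ runs over distinct irreducible hypersurfaces, $\sum|a_H|\,\|[H]\|<\infty$, and $R^\pm$ are positive closed currents with no mass on any germ of hypersurface. By Lemma \ref{lem-dsh}, an inverse branch $\gamma$ at a point outside $Z$ satisfies $\gamma^*\mu=(d_0/d_k)\mu$. As $\gamma$ is a local biholomorphism, $\gamma^*\Delta=\Delta$. So $\gamma^*$ preserves $\sum a_H[H]$ and $R^+-R^-$ separately.

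Consequently,
$$R^+-R^-=d_k^{-n}(f^n)_*(R^+)-d_k^{-n}(f^n)_*(R^-)\quad\text{on }U_n .$$
The left-hand side has no mass outside $U_n$. By \eqref{eq-mass}, it vanishes.

For $a\ne0$, let $D_a$ be the union of the hypersurfaces $H$ with $a_H=a$. This union is finite, because the volumes of hypersurfaces of $X$ are bounded below. It is enough to show that if $D_a$ is not empty, then one of its components is contained in $Z$. Indeed, only finitely many values of $a$ can then occur.

Assume that $D_a\ne\varnothing$ has no component in $Z$. Every inverse branch $\gamma$ at a point outside $Z$ satisfies $\gamma^{-1}(D_a)=D_a$ near that point. By induction on $n$, the set $D_a\cap U_n$ is dense in $D_a$. Moreover, $(f^n)_*[D_a]=d_k^n[D_a]$ on $U_n$. Hence $\|(f^n)_*[D_a]\|\ge d_k^n\|[D_a]\|$ for all $n$, which contradicts \eqref{eq-mass}.
\end{proof}

The last ingredient does not require equality in \eqref{eq-ineq}.

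\begin{lemma}\label{lem-class}
Let $D\subset X$ be a hypersurface, possibly empty. Let $\Gamma'$ be a dense Zariski open subset of $\wG$ which is mapped into $X\setminus D$ by $\Pi_1$ and $\Pi_2$. If a class $c\in H^1(X\setminus D,\R)$ satisfies $\Pi_1^*c=\Pi_2^*c$ on $\Gamma'$, then $c=0$.
\end{lemma}

\begin{proof}
Let $H_i$ be the components of $D$. There is an exact sequence
$$0\to H^1(X,\R)\to H^1(X\setminus D,\R)\to\bigoplus_i\R\,[H_i]\to H^2(X,\R),$$
in which the third arrow takes the periods on small loops around the $H_i$. Let $r_i$ be these periods for $c$. By the $\ddc$-lemma, there is a real function $\phi$ with $\ddc\phi=\sum r_i[H_i]$. The class $c-\{d^c\phi\}$ comes from $H^1(X,\R)$. By Hodge theory, $c$ is thus represented by
$$\theta:=d^c\phi+\mathrm{Re}\,\beta,$$
where $\beta$ is a holomorphic $1$-form on $X$.

Put $\phi':=\phi\circ\Pi_1-\phi\circ\Pi_2$ and $\beta':=\Pi_1^*\beta-\Pi_2^*\beta$. The form $d^c\phi'+\mathrm{Re}\,\beta'$ is exact on $\Gamma'$. The current $\ddc\phi'$ is a real divisor, and its coefficients are periods of this form. So they vanish, and $\phi'$ is constant on each component of $\wG$. Then $\mathrm{Re}\,\beta'$ is exact on $\Gamma'$, hence on $\wG$, and so $\beta'=0$. We have proved that $\Pi_1^*\theta=\Pi_2^*\theta$ as differential forms.

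For almost every path, it follows that $\theta=g_n^*\theta$ at $x_0$, and
$$\|\theta(x_0)\|\le\|Dg_n(x_0)\|\,\|\theta(x_n)\| .$$
By Lemma \ref{lem-exp}, the right-hand side tends to $0$ in probability. So $\theta$ vanishes $\mu$-almost everywhere. But $\theta$ is the real part of a meromorphic $1$-form, and $\mu$ has no mass on proper analytic sets. Hence $\theta=0$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm-corr}]
The inequality was obtained in Lemma \ref{lem-local}. Assume that it is an equality, and let $D$ be the support of the divisor $\Delta$. On $X\setminus D$, the local functions $\log(\mu/|dz|^2)$ are pluriharmonic. So locally $\mu=|\eta|^2$, where $\eta$ is a non-vanishing holomorphic $k$-form, unique up to a constant of modulus $1$. Analytic continuation of $\eta$ defines a monodromy homomorphism
$$\alpha:H_1(X\setminus D,\Z)\to\R/\Z .$$
Let $\Gamma'\subset\wG$ be the set of points whose two images are outside $D\cup Z$. By Lemma \ref{lem-dsh}, the local determinations of $\Pi_2^*\eta/\Pi_1^*\eta$ on $\Gamma'$ have constant modulus, so they are constant. Hence $\Pi_1^*\alpha=\Pi_2^*\alpha$ on $\Gamma'$.

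Suppose that $\alpha$ takes a value outside $\Q/\Z$. Choose a $\Q$-linear map $\R/\Q\to\R$ which does not vanish at this value. Composing it with $\alpha$, we get a non-zero class $c\in H^1(X\setminus D,\R)$ with $\Pi_1^*c=\Pi_2^*c$. This contradicts Lemma \ref{lem-class}. So $\alpha$ takes values in $\Q/\Z$. As $H_1(X\setminus D,\Z)$ is finitely generated, $\alpha$ has finite order $m$.

The form $\Omega:=\eta^m$ is single-valued on $X\setminus D$, and $\mu=|\Omega|^{2/m}$. Near a point of $D$, the density of $\mu$ is a positive smooth function times $\prod|s_H|^{-2a_H}$, where $s_H$ is a local equation of $H$. So $\Omega$ becomes bounded after multiplication by a power of $\prod s_H$, and it extends meromorphically to $X$. By Lemma \ref{lem-dsh}, the meromorphic function $\Pi_2^*\Omega/\Pi_1^*\Omega$ has modulus $(d_k/d_0)^{m/2}$. This gives \eqref{eq-inv}.

\vskip5pt
Conversely, let $\Omega$ be any form satisfying \eqref{eq-inv}, and write $|\Omega|^{2/m}=h'\omega^k$. The function $\log h'$ is d.s.h., hence $\mu$-integrable. For almost every path,
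$$\log h'(x_0)=\log h'(x_1)+\log J_1+\log(d_k/d_0).$$
Integrating against $\bP$, we get equality in \eqref{eq-ineq}. By Lemma \ref{lem-dsh}, the density $h$ of $\mu$ is positive almost everywhere and satisfies the same identity. So $(h'/h)(x_0)$ is invariant under the shift, and $h'/h$ is constant by ergodicity.
\end{proof}

We will use that dynamical degrees are preserved by dominant meromorphic semi-conjugacies between compact K\"ahler manifolds of the same dimension \cite{DN,DNT}.

\begin{proof}[Proof of Theorem \ref{thm-map}]
Here $d_0=1$. Clearly (1) implies (2). By \eqref{eq-ineq} and Lemma \ref{lem-dim}, (2) implies (3). By Theorem \ref{thm-corr}, (3) implies (4).

\vskip5pt
Assume (4), and let $D$ be the union of the zeros and poles of $\Omega$. Replacing $\Omega$ by a root, we can assume that the monodromy of $\Omega^{1/m}$ on $X\setminus D$ has order exactly $m$. Then
$$Y_0:=\big\{(x,\zeta)\in K_X:\ x\notin D,\ \zeta^m=\Omega(x)\big\}$$
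is a connected cyclic covering of $X\setminus D$. Its closure in the K\"ahler manifold $\P(K_X\oplus\C)$ is an irreducible analytic set. Let $Y$ be a K\"ahler desingularization of this set, and $\pi:Y\to X$ the projection. The formula
$$F(x,\zeta):=\big(f(x),\,c^{1/m}(Df_x^*)^{-1}\zeta\big)$$
defines a dominant meromorphic self-map of $Y$ with $\pi\circ F=f\circ\pi$. The tautological $k$-form $\eta$ on $Y$ is meromorphic and satisfies $\eta^m=\pi^*\Omega$. It is square integrable, hence holomorphic.

For $l\ge1$, the operator $d_k^{-l/2}F^*$ acts on $H^0(Y,K_Y^{\otimes l})$, by Hartogs' theorem, and preserves $s\mapsto\int_Y|s|^{2/l}$. So its positive and negative powers are bounded. It is therefore diagonalizable, with eigenvalues of modulus $1$. By Theorem \ref{thm-corr} applied to $F$, for every eigenvector $s$, the measure $|s|^{2/l}$ is proportional to the equilibrium measure of $F$. The ratio of two eigenvectors thus has constant modulus, and is constant. So $H^0(Y,K_Y^{\otimes l})=\C\eta^l$ for all $l$, and $Y$ has Kodaira dimension $0$. This proves (5).

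\vskip5pt
Assume (5). After blowing up $Y$, we can suppose that $\pi$ is holomorphic. Choose $l$ such that $H^0(Y,K_Y^{\otimes l})$ is a line, and let $s$ generate it. Then $F^*s=cs$ for some $c$, and integration gives $|c|^{2/l}=d_k$. By Theorem \ref{thm-corr}, the equilibrium measure $\mu_F$ of $F$ is proportional to $|s|^{2/l}$. For a smooth function $\phi$ on $X$, we have
$$\int_Yd_k^{-n}(F^n)_*(\phi\circ\pi)\,\pi^*(\omega^k)=\deg\pi\int_X\phi\;d_k^{-n}(f^n)^*(\omega^k).$$
Letting $n\to\infty$ and using \eqref{eq-gap} for $F$, we get $\pi_*(\mu_F)=\mu$. So $\mu$ is absolutely continuous, and (1) holds.
\end{proof}

\section{Latt\`es and non-Latt\`es examples}\label{sec-lattes}

The examples are obtained by composing the duplication maps of two elliptic fibrations on the same surface. The fibrations are chosen so that the first dynamical degree stays below the topological degree.

\begin{proof}[Proof of Theorem \ref{thm-ex}]
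Consider an elliptic curve $w^2=p(t)$ with $p(t)=t(\alpha t^2+\beta t+\gamma)$. Multiplication by $2$ induces on the $t$-line the map of degree $4$
\begin{equation}\label{eq-dup}
R(t)=\frac{(\alpha t^2-\gamma)^2}{4\alpha\,p(t)},\qquad\text{which satisfies}\qquad\frac{R'(t)^2}{p(R(t))}=\frac4{p(t)} .
\end{equation}
Let $a(x)$ and $b(x)$ be general polynomials of degree $2$. Write
$$Q(x,y):=b(x)y-a(x)=\alpha(y)x^2+\beta(y)x+\gamma(y),$$
where $\alpha,\beta,\gamma$ have degree $1$. Put $P:=xy(y-1)Q$ and $\Omega:=(dx\wedge dy)^2/P$. In each variable separately, $P$ is a cubic of the above form. Applying \eqref{eq-dup} in each variable gives the maps
$$f_1(x,y):=\Big(\frac{(\alpha x^2-\gamma)^2}{4\alpha x\,Q},\ y\Big),\qquad f_2(x,y):=\Big(x,\ \frac{(by^2-a)^2}{4b\,y(y-1)\,Q}\Big).$$
They have topological degree $4$ and satisfy $f_i^*\Omega=4\Omega$.

The map $f:=f_2\circ f_1$ has $d_2=16$, and $f^*\Omega=16\,\Omega$. The non-trivial components of $f_1$ and $f_2$ have bidegrees at most $(4,2)$ and $(4,4)$ in $(x,y)$. So the components of $f$ have bidegrees at most $(4,2)$ and $(16,12)$. Matrices of bidegrees are submultiplicative under composition. Hence $d_1$ is at most the spectral radius of
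$$\begin{pmatrix}4&2\\16&12\end{pmatrix},$$
which is $8+4\sqrt3<15$. By Theorem \ref{thm-corr}, $\mu$ is proportional to $|\Omega|$.

\vskip5pt
The polar curve $C$ of $\Omega$ consists of the lines $x=0,\infty$, the lines $y=0,1,\infty$, and the graph of $a/b$. It is a nodal curve of bidegree $(4,4)$. So the minimal resolution $S$ of the double covering $w^2=P(x,y)$ is a projective K3 surface, with holomorphic form $\eta=dx\wedge dy/w$. The map $f$ lifts to a map $F$ of $S$ with $F^*\eta=4\eta$. By Theorem \ref{thm-corr}, the equilibrium measure of $F$ is proportional to $|\eta|^2$.

We claim that $S$ has Picard number at most $16$ for very general $a,b$. We use standard facts on K3 surfaces, see \cite{Hu}. The functions $a/b$ depend on $5$ parameters, and the group of automorphisms of $\P^1\times\P^1$ preserving the five lines has dimension $1$. Up to automorphisms of the target, the map $S\to\P^1\times\P^1$ is determined by two elliptic pencils, and a K3 surface has at most countably many of these. So a given K3 surface occurs for at most countably many curves in the parameter space. By the Torelli theorem, the period map of our family has generic rank at least $4$. The periods of K3 surfaces of Picard number at least $17$ lie in a countable union of analytic sets of dimension $3$. The claim follows.

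Fix such $a,b$. The transcendental lattice of $S$ has rank at least $6$. A $2$-dimensional torus dominating $S$ would be algebraic, so its transcendental lattice would have rank at most $5$. As pull-back embeds the first lattice in the second, no such torus exists.

Finally, suppose that $\sigma:A\dashrightarrow\P^1\times\P^1$ semi-conjugates an affine map $L$ of a $2$-dimensional torus to $f$. Both $\sigma^*\Omega$ and $(dz_1\wedge dz_2)^2$ satisfy \eqref{eq-inv} for $L$. By Theorem \ref{thm-corr}, they are proportional. So $P\circ\sigma$ is the square of a meromorphic function, and $\sigma$ lifts to a dominant map $A\dashrightarrow S$. This is a contradiction.
\end{proof}

In the next proof, a measurable invariant metric replaces the Green current used in \cite{BD}. The last step follows Berteloot--Loeb \cite{BL}.

\begin{proof}[Proof of Theorem \ref{thm-lattes}]
Put $\delta:=d_k^{1/k}$ and write $\mu=h\,\omega^k$. The measures $\mu$ and $\omega^k$ have the same null sets.

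\vskip5pt
\noindent\textbf{Claim 1.} There is a measurable $(1,1)$-form $T$, positive definite almost everywhere, such that $f^*T=\delta T$ and $T^k$ is proportional to $\mu$.

\vskip5pt
The forms $\omega_n:=\delta^{-n}(f^n)^*(\omega)$ are bounded in $L^1$, and so are their averages $T_N:=N^{-1}\sum_{n<N}\omega_n$. By Koml\'os' theorem \cite{Ko}, a bounded sequence in $L^1$ has a subsequence whose Ces\`aro means converge almost everywhere. Let $T$ be such a limit for $(T_N)$. As $\delta^{-1}f^*T_N-T_N=(\omega_N-\omega_0)/N$ tends to $0$ in $L^1$, we have $f^*T=\delta T$ almost everywhere.

Since $\omega_n^k=(h\circ f^n)^{-1}\mu$ pointwise, the concavity of $\det^{1/k}$ gives
$$(T_N^k/\mu)^{1/k}\ge\frac1N\sum_{n<N}h^{-1/k}\circ f^n .$$
By Birkhoff's theorem and concavity again, $T^k>0$ almost everywhere. The function $T^k/\mu$ is invariant, hence constant. This proves Claim 1.

\vskip5pt
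\noindent\textbf{Claim 2.} There is a holomorphic embedding $\iota:\B\to X$ of a ball of $\C^k$ such that $\iota^*T$ is almost everywhere the Euclidean form. Moreover, $f^n\circ\iota\circ R=\iota$ for some $n\geq 1$ and some contracting similarity $R:\B\to\B$.

\vskip5pt
For the metric $T$, the map $Dg_n(x_0)$ is a similarity. By recurrence to a set where $T$ is comparable to $\omega$, all the exponents are equal. So $\|Dg_n(x_0)\|\,\|Dg_n(x_0)^{-1}\|=e^{o(n)}$ for almost every path. We also have $\tau(x_n)=e^{o(n)}$.

Choose a compact set $K$ with $\mu(K)>1/2$ on which $T$ is continuous and positive definite. Call a path typical if it satisfies the two estimates above, if $T=\delta^ng_n^*T>0$ at $x_0$ for all $n$, if it visits $K$ with frequency $\mu(K)$, and if it returns infinitely often to every neighbourhood of $x_0$. Almost every path is typical. By Fubini's theorem, there are a block $(B,\Gc)$ and $g\in\Gc$ such that $(y,g)$ is typical for almost every $y\in B$. Fix one such point $y_0$.

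For each large $n$, choose a chart containing $g_n(B)$, and consider the matrix $M_n(y):=Dg_n(y_0)^{-1}Dg_n(y)$. Write $g_{n+1}=\gamma_n\circ g_n$. Then
$$M_{n+1}(y)=Dg_n(y_0)^{-1}\Big[D\gamma_n(g_n(y_0))^{-1}D\gamma_n(g_n(y))\Big]Dg_n(y_0)\,M_n(y).$$
By \eqref{eq-loj} and \eqref{eq-block}, we get $M_{n+1}=\big(I+O(e^{-\lambda n+o(n)})\big)M_n$. So $M_n$ converges uniformly on $B$ to the differential of a local biholomorphism $\Psi:B\to\C^k$.

If $(y,g)$ is typical, then $g_n(y)$ and $g_n(y_0)$ are both in $K$ for infinitely many $n$. Their distance tends to $0$. Along these integers,
$$T(y)=\delta^nDg_n(y)^*\,T(g_n(y))=(1+o(1))\,M_n(y)^*\,T(y_0).$$
So $T$ is almost everywhere on $B$ the pull-back by $\Psi$ of the constant form $T(y_0)$. We obtain $\iota$ by inverting $\Psi$ near $y_0$ and making an affine change of coordinates. By recurrence and \eqref{eq-block}, some $g_n$ with $n\geq 1$ maps $\iota(\B)$ into itself. Then $R:=\iota^{-1}\circ g_n\circ\iota$ multiplies the Euclidean form by $\delta^{-n}$, so it is a similarity. This proves Claim 2.

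\vskip5pt
The maps $f^{nj}\circ\iota\circ R^j$, defined on the increasing sets $R^{-j}(\B)$, glue to a meromorphic map $\sigma:\C^k\dashrightarrow X$. The form $\sigma^*T$ is Euclidean almost everywhere. Let $G$ be the group of holomorphic isometries $\gamma$ of $\C^k$ with $\sigma\circ\gamma=\sigma$. It is discrete, since $\sigma$ is injective on $\B$.

If $\sigma$ is a local biholomorphism at two points with the same image, the corresponding germ $\sigma^{-1}\circ\sigma$ is an isometry and extends to an element of $G$. So $\sigma$ induces a map on $\C^k/G$ which is injective outside a null set. The volume of $\C^k/G$ is therefore at most $\int_XT^k<\infty$. By Bieberbach's theorem, the translations in $G$ form a lattice $G_0$. Thus $\sigma$ descends to a dominant meromorphic map from the torus $\C^k/G_0$ to $X$.

A germ of $\sigma^{-1}\circ f\circ\sigma$ at a general point is a similarity. It extends to an affine map $L$ with $\sigma\circ L=f\circ\sigma$. This identity gives $LGL^{-1}\subset G$, hence $LG_0L^{-1}\subset G_0$. So $L$ descends to the torus, and $f$ is of Latt\`es type.
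\end{proof}

\end{document}
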